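# The structure of high-frequency solutions for the fractional Laplacian, with sharp eigenfunction and gradient estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_a$ be the restricted Dirichlet realization of $(-\Delta)^a$, $a>0$, on a bounded smooth domain $\Omega\subset\mathbb R^n$. We construct a $\lambda$-dependent order-reducing operator that transforms $P_a-\lambda^{2a}$ into the Dirichlet Helmholtz operator $P_1-\lambda^2$, up to terms that move frequencies by a bounded amount. It follows that for every $2\le q\le\infty$ the spectral clusters of $P_a$ obey the same $L_q$-bounds, up to the boundary, as those of the Dirichlet Laplacian. In particular, we obtain the optimal exponents for all $q$ in the plane. In all dimensions, an eigenfunction with eigenvalue $\lambda^{2a}$ satisfies

$$|\partial^\alpha u(x)|\le C_\alpha\lambda^{\frac{n-1}2+|\alpha|}\min\{1,\lambda d(x)\}^{a-|\alpha|}\|u\|_{L_2},\qquad d(x)=\operatorname{dist}(x,\partial\Omega).$$

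When lines have finite order of contact with $\partial\Omega$, we also show that eigenfunctions propagate along billiard trajectories. For $\frac12\le a<1$ this gives observability of the fractional Schrödinger equation under the geometric control condition.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain with $C^\infty$-boundary, and let $a>0$. Denote by $P_a$ the selfadjoint operator in $L_2(\Omega)$ defined by the homogeneous Dirichlet problem

$$(-\Delta)^au=f\text{ on }\Omega,\qquad u=0\text{ on }\mathbb R^n\setminus\Omega.\tag{1.1}$$

The main case is $0<a<1$, where $P_a$ differs from the spectral power of the Dirichlet Laplacian $P_1$. The clamped plate operator $P_2$ is also included.

For a fixed $f$, the solutions are well understood. Ros-Oton and Serra [RS14] proved Hölder continuity of $u/d^a$. Grubb [G15, G14] identified the solution spaces as $a$-transmission spaces, which are built from order-reducing operators preserving support in $\overline\Omega$. Her recent paper [G26] decomposes these spaces also over nonsmooth domains, and derives gradient estimates extending those of Fall and Jarohs [FJ21].

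Much less is known about the equation $(P_a-\lambda^{2a})u=f$ as $\lambda\to\infty$, since elliptic estimates do not capture the oscillation of $u$. For $a=1$ there is a rich theory, which includes the eigenfunction bounds of Grieser [Gr02], Sogge [So02] and Smith and Sogge [SS07], and propagation along billiard trajectories [MS78, GL93].

For $0<a<1$, Kwaśnicki [K11, K12] analysed the half-line and the interval. In higher dimensions, Frank and Geisinger [FG16] and Ivrii [I16] obtained two-term eigenvalue asymptotics, and Huang, Sire and Zhang [HSZ21] proved eigenfunction bounds on compact subsets of $\Omega$. Sharp $L_q$- and $L_\infty$-bounds up to the boundary are listed as an open problem in [Zh26, Sect. 1.5].

We show that the high-frequency problem for $P_a$ reduces to the one for $P_1$. Put $h=1/\lambda$ and

$$A_a=h^{2a}P_a-1,\qquad \|u\|_s=\|\langle hD\rangle^su\|_{L_2(\mathbb R^n)},\qquad N_a(u)=\|(|A_a|+h)^{1/2}u\|_{L_2}.$$

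The form domain of $A_a$ is $\dot H^a(\overline\Omega)=\{u\in H^a(\mathbb R^n)\mid\operatorname{supp}u\subset\overline\Omega\}$.

On the structure of the operator:

**Theorem 1.1.** *There are $C,\delta,h_0>0$ such that the following holds for $0<h\le h_0$. There is a pseudodifferential operator $T$ of order $1-a$ mapping $\dot H^1(\overline\Omega)$ onto $\dot H^a(\overline\Omega)$, with $C^{-1}\|v\|_1\le\|Tv\|_a\le C\|v\|_1$. There is a selfadjoint pseudodifferential operator $B$, of norm $\le C$ in $L_2(\mathbb R^n)$, such that*

$$\big|(A_aTv,Tw)-((A_1+hB)v,w)\big|\le Ch^\delta N_1(v)N_1(w),\qquad v,w\in\dot H^1(\overline\Omega).\tag{1.2}$$

Write the eigenvalues of $P_a$ in increasing order as $\lambda_j(a)^{2a}$, and call $\lambda_j(a)$ the frequencies. Let $\Pi^a_\mu$ be the spectral projection onto the frequencies in $[\mu,\mu+1)$, and set

$$\Gamma_{a,q}(\lambda)=\sup_{0\le\mu\le\lambda}\|\Pi^a_\mu\|_{L_2(\Omega)\to L_q(\Omega)}.$$

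On spectral clusters:

**Theorem 1.2.** *For $2\le q\le\infty$ and all large $\lambda$,*

$$\Gamma_{a,q}(\lambda)\le C\,\Gamma_{1,q}(2\lambda),\qquad\Gamma_{1,q}(\lambda)\le C\,\Gamma_{a,q}(2\lambda).\tag{1.3}$$

*Thus, on each domain and for each $q$, the optimal growth exponent is independent of $a$.*

**Corollary 1.3.** *Let $\lambda\ge1$ and $u=\Pi_\lambda^au$; for example, $P_au=\lambda^{2a}u$.*

$1^\circ$ *Let $q\ge8$ if $n=2$, $q\ge5$ if $n=3$, and $q\ge4$ if $n\ge4$, with $q=\infty$ allowed. Then*

$$\|u\|_{L_q(\Omega)}\le C\lambda^{n(\frac12-\frac1q)-\frac12}\|u\|_{L_2}.\tag{1.4}$$

*For clusters, the exponent is optimal on every $\Omega$.*

$2^\circ$ *If $n=2$ and $2\le q\le8$, then*

$$\|u\|_{L_q(\Omega)}\le C\lambda^{\frac23(\frac12-\frac1q)}\|u\|_{L_2}.\tag{1.5}$$

*For clusters, the exponent is optimal on the disc.*

On boundary decay and gradients:

**Theorem 1.4.** *For $\lambda\ge1$, $u=\Pi^a_\lambda u$ and $\alpha\in\mathbb N_0^n$,*

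$$|\partial^\alpha u(x)|\le C_\alpha\lambda^{\frac{n-1}2+|\alpha|}\min\{1,\lambda d(x)\}^{a-|\alpha|}\|u\|_{L_2},\qquad x\in\Omega.\tag{1.6}$$

On propagation and control (the terminology is recalled in Section 3):

**Theorem 1.5.** *Assume that no straight line has contact of infinite order with $\partial\Omega$.*

$1^\circ$ *Let $u_k\in D(P_a)$, $\|u_k\|_{L_2}=1$, $\lambda_k\to\infty$ and $\|(P_a-\lambda_k^{2a})u_k\|_{L_2}=o(\lambda_k^{2a-1})$. Then every semiclassical measure of $(u_k)$ is a probability measure on $\overline\Omega\times\mathbb S^{n-1}$, invariant under the generalized billiard flow.*

$2^\circ$ *Let $\omega\subset\overline\Omega$ be relatively open and meet every generalized billiard trajectory. Then for large $\lambda$ and all $u\in D(P_a)$,*

$$\|u\|_{L_2}\le C\lambda^{1-2a}\|(P_a-\lambda^{2a})u\|_{L_2}+C\|u\|_{L_2(\omega)}.\tag{1.7}$$

*Moreover,*

$$\|u_0\|_{L_2}^2\le C_{t_0}\int_0^{t_0}\|e^{itP_a}u_0\|^2_{L_2(\omega)}\,dt,\qquad u_0\in L_2(\Omega),\tag{1.8}$$

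*holds for every $t_0>0$ if $\frac12<a<1$, and for large $t_0$ if $a=\frac12$.*

Biccari [B22] proved (1.8) by a Pohozaev identity, for neighborhoods of a suitable large part of the boundary. To our knowledge, the results above are new for every noninteger $a$. We do not track the dependence of the constants on $a$. For $n\ge3$ and small $q$, Theorem 1.2 reduces the determination of the exponent to the classical case, but does not compute it.

The proof starts from the identity

$$|\xi|^{2a}-1=m(\xi)(|\xi|^2-1),\qquad m>0,\tag{1.9}$$

and a Wiener–Hopf factorization of $m$ in the conormal direction. On the half-line this device is due to Kwaśnicki [K11]. In higher dimensions the exact factors are not standard symbols. We regularize them, which produces errors of size $h^\delta$, far above the scale $h$ of a spectral cluster. These errors can be made to vanish to second order on $|\xi|=1$. On a cluster, each order of vanishing gains a factor $h^{1/2}$ by Rellich's identity, and this makes them negligible.

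*Plan of the paper.* Section 2 introduces spaces and operators, and Section 3 collects what is needed for $a=1$. Section 4 constructs $T$ and proves Theorem 1.1. Section 5 transfers eigenvalues and quasimodes. The $L_q$- and gradient estimates are proved in Section 6, and Theorem 1.5 in Section 7. The Appendix contains two auxiliary lemmas.

## 2. Preliminaries

### 2.1 Function spaces

We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, $D=-i\partial$ and $\mathcal Fu=\hat u=\int e^{-ix\cdot\xi}u\,dx$. The $L_2$-norm and scalar product are $\|\cdot\|$ and $(\cdot,\cdot)$, and $H^s_h$ is $H^s(\mathbb R^n)$ with the norm $\|\cdot\|_s$. Restriction to $\Omega$ is denoted $r^+$. Extension by zero is denoted $e^+$, and is usually tacit. For a scale $X^s$ on $\mathbb R^n$, $\overline X^s=r^+X^s$ is the restricted space, and $\dot X^s$ is the subspace supported in $\overline\Omega$.

Constants never depend on $h$. Fix an even $\chi\in C_0^\infty((-2,2);[0,1])$ equal to 1 on $[-1,1]$, and write $\chi(\xi)=\chi(|\xi|)$ for vectors.

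Let $b\in\{1,a\}$. Put $p_b(\xi)=|\xi|^{2b}-1$, $Q_b=p_b(hD)$ and $Q=Q_1$; these operators act on $\mathbb R^n$. The form of $A_b$ is $(A_bv,w)=(Q_bv,w)$ on $\dot H^b(\overline\Omega)$. Since $A_b\ge-1$,

$$\|v\|_b\simeq\|(|A_b|+1)^{1/2}v\|\le h^{-1/2}N_b(v).\tag{2.1}$$

The operator $\operatorname{sgn}A_b$, with $\operatorname{sgn}0=1$, preserves the last two norms.

Fix $\kappa_0\in(0,\frac12]$ so small that $|t^{2b}-1|\le\kappa_0$ implies $t\le2$ for both values of $b$. Let $J$ be the largest integer with $2^Jh\le\kappa_0$. We decompose $v=\sum_{j=0}^{J+1}v_j$ according to the spectral sets

$$|A_b|\le h\ \ (j=0),\qquad 2^{j-1}h<|A_b|\le2^jh\ \ (1\le j\le J),\qquad|A_b|>2^Jh\ \ (j=J+1).$$

Then

$$N_b(v_j)\simeq(2^jh)^{1/2}\|v_j\|_b,\qquad\widetilde N_b(v):=\sum_{j=0}^{J+1}N_b(v_j)\le C|\log h|^{1/2}N_b(v).\tag{2.2}$$

### 2.2 The $a$-transmission spaces

Let $X^s$ be the Bessel-potential space $H^s_q$ if $2\le q<\infty$, and the Hölder–Zygmund space $C^s_*$ if $q=\infty$. In both cases $L_q\subset X^0$. Grubb's order-reducing operator $\Lambda_+^{(a)}$ is an isomorphism $\dot X^s\to\dot X^{s-a}$ for all $s$, and the transmission space $X^{a(2a)}$ consists of the $u$ with $\Lambda_+^{(a)}u\in e^+\overline X^a$.

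For every $a>0$, the map $r^+(-\Delta)^a\colon X^{a(2a)}\to\overline X^0$ is Fredholm ([G15, Th. 4.4], [G14, Th. 3.2]). Iteration of the regularity statements in these theorems shows that the eigenfunctions of $P_a$ lie in $X^{a(2a)}$ for every $q$; see [G15a].

**Lemma 2.1.** *Let $2\le q\le\infty$. Finite sums $u$ of eigenfunctions of $P_a$ satisfy*

$$\|u\|_{X^a}\le C\|u\|_{L_q}^{1/2}\big(\|P_au\|_{L_q}+\|u\|_{L_q}\big)^{1/2}.\tag{2.3}$$

*Proof.* Write $\Lambda_+^{(a)}u=e^+w$. The Fredholm property gives $\|w\|_{\overline X^a}\le C(\|P_au\|_{L_q}+\|u\|_{L_q})$. The continuity of $\Lambda^{(a)}_+$ gives $\|w\|_{\overline X^{-a}}\le C\|u\|_{L_q}$. Moreover,

$$\|w\|_{L_q}\le C\|w\|_{\overline X^{-a}}^{1/2}\|w\|_{\overline X^{a}}^{1/2}.$$

On $\mathbb R^n$ this follows by summing Littlewood–Paley pieces, and it passes to $\Omega$ by a universal extension operator [R99]. Finally, $\|u\|_{X^a}\le C\|e^+w\|_{X^0}\le C\|w\|_{L_q}$. ∎

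### 2.3 Symbols with a slowly growing parameter

Let $\operatorname{Op}(\sigma)=\sigma^w(x,hD)$ be the semiclassical Weyl quantization. Our symbols depend on a second, large parameter $R$. We call $\sigma$ *tame of order $l$* if for all $\alpha,\alpha'$ there are $C,K$, independent of $h$ and $R$, with

$$|\partial_x^{\alpha'}\partial_\xi^\alpha\sigma|\le CR^K\langle\xi\rangle^{l-|\alpha|}.$$

Tame amplitudes $\sigma(x,y,\xi)$ are defined likewise. Each estimate in the standard calculus [Zw12, Ch. 4, 9] involves only finitely many seminorms, so we have the following rules.

(i) An operator with tame amplitude $\sigma(x,y,\xi)$ has Weyl symbol $\sigma(x,x,\xi)+h\sigma_1$, with $\sigma_1$ tame of the same order.

(ii) If $\sigma,\sigma'$ are tame of orders $l,l'$, then $\operatorname{Op}(\sigma)\operatorname{Op}(\sigma')$ has symbol $\sigma\sigma'+\frac h{2i}\{\sigma,\sigma'\}+h^2\sigma''$, with $\sigma''$ tame of order $l+l'$.

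(iii) If $\sigma$ is tame of order $l$, then

$$\|\operatorname{Op}(\sigma)\|_{H_h^s\to H_h^{s-l}}\le C\sup\langle\xi\rangle^{-l}|\sigma|+O(h^{1/2}R^K).$$

Only finitely many exponents $K$ occur in the estimates below, and they do not depend on any relation between $R$ and $h$. **We take $R=h^{-\varepsilon}$, with $\varepsilon>0$ so small that $R^K\le h^{-1/4}$ for all of them.**

## 3. Results known for the Dirichlet Laplacian

**Theorem 3.1** ([So02], [SS07]). *For $a=1$, the estimates (1.4) and (1.5) hold in the stated ranges. On the disc, the whispering gallery eigenfunctions attain the exponent in (1.5).*

Let $v_k$ be bounded in $L_2(\Omega)$ and let $h=h_k\to0$. A measure $\mu$ on $\mathbb R^{2n}$ is a *semiclassical measure* of $(v_k)$ if, along a subsequence, $(\operatorname{Op}(\sigma)e^+v_k,e^+v_k)\to\int\sigma\,d\mu$ for all $\sigma\in C_0^\infty(\mathbb R^{2n})$.

Let $\Sigma$ be the compact space obtained from $\overline\Omega\times\mathbb S^{n-1}$ by identifying each direction over $\partial\Omega$ with its reflection. If no line has contact of infinite order with $\partial\Omega$, the generalized rays of Melrose and Sjöstrand [MS78], including gliding rays, define a continuous flow on $\Sigma$. This is the *generalized billiard flow*. Invariance of $\mu$ refers to its image on $\Sigma$.

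The next theorem goes back to Gérard and Leichtnam [GL93]. It is the case of a real joint measure in the local transport formula of Galkowski, Spence and Wunsch [GSW20, Sect. 4]. We use it only for Theorem 1.5.

**Theorem 3.2.** *Assume that there is no contact of infinite order. Let $v_k\in H^2(\Omega)\cap H^1_0(\Omega)$ satisfy $A_1v_k=hf_k$, with $v_k,f_k$ bounded in $L_2(\Omega)$. Suppose that*

$$\operatorname{Im}(\operatorname{Op}(\sigma)e^+f_k,e^+v_k)\to0\quad\text{for all real }\sigma\in C_0^\infty(\mathbb R^{2n}).$$

*Then the semiclassical measures of $(v_k)$ are carried by $\overline\Omega\times\mathbb S^{n-1}$ and are invariant.*

We also need a version of the Rellich bound for spectral clusters, cf. Barnett and Hassell [BH11]. Here $Q$ acts on the extension by zero, so $Qv$ contains a layer on $\partial\Omega$.

**Lemma 3.3.** *If $v$ lies in the spectral subspace $|A_1|\le\kappa$, where $h\le\kappa\le1$, then $\|Qv\|_{-1}\le C\kappa^{1/2}\|v\|$. Consequently,*

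$$\|Qv\|_{-1}\le C\widetilde N_1(v)\quad\text{for all }v\in\dot H^1(\overline\Omega).\tag{3.1}$$

*Proof.* Let $Y$ be a smooth vector field equal to the exterior unit normal on $\partial\Omega$. Integration by parts gives

$$2\operatorname{Re}\int_\Omega(\Delta v+h^{-2}v)\,Y\bar v\,dx=\|Yv\|^2_{L_2(\partial\Omega)}+O(\|\nabla v\|^2+h^{-2}\|v\|^2).$$

Since $\|\nabla v\|\le2h^{-1}\|v\|$, we get $h^3\|Yv\|^2_{L_2(\partial\Omega)}\le C\kappa\|v\|^2$. For $w\in H^1(\mathbb R^n)$, Green's formula and the trace inequality $\|w\|_{L_2(\partial\Omega)}\le Ch^{-1/2}\|w\|_1$ then give

$$|(Qv,w)|\le\|A_1v\|\|w\|+h^2\|Yv\|_{L_2(\partial\Omega)}\|w\|_{L_2(\partial\Omega)}\le C\kappa^{1/2}\|v\|\|w\|_1.$$

To obtain (3.1), apply this to $v_0,\dots,v_J$, and use $\|Qv_{J+1}\|_{-1}\le\|v_{J+1}\|_1$ and (2.2). ∎

## 4. An order-reducing operator depending on the spectral parameter

### 4.1 The symbol

The function $m$ in (1.9) is positive and continuous, is smooth for $\xi\ne0$, and equals $a$ on $|\xi|=1$. Write $m=\langle\xi\rangle^{2a-2}e^{\ell}$. For $|\xi|<1$,

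$$\ell(\xi)=\log(1-|\xi|^{2a})-\log(1-|\xi|^2)-(a-1)\log(1+|\xi|^2),$$

and $\ell(\xi/|\xi|^2)=\ell(\xi)$. With $\gamma=\min\{2a,1\}$, it follows that

$$|\partial^\alpha\ell(\xi)|\le C_\alpha|\xi|^{-|\alpha|}\min\{|\xi|,|\xi|^{-1}\}^\gamma.\tag{4.1}$$

Let $\mathcal W=\mathcal FL_1(\mathbb R^n)$ be the Wiener algebra, whose norm is dilation invariant. By (4.1), the dyadic piece of $\ell$ at $|\xi|\simeq2^j$ has $\mathcal W$-norm $O(2^{-\gamma|j|})$. Hence $\ell\in\mathcal W$.

**Lemma 4.1.** *For large $R$ there is a smooth function $F(\nu,\xi)$ on $\mathbb S^{n-1}\times\mathbb R^n$ with the following properties, where the constants are independent of $R$.*

$1^\circ$ *$F-(a-1)\log\langle\xi\rangle$ is tame of order 0, with $\nu$ in the role of $x$.*

$2^\circ$ *The distributions $\mathcal F^{-1}e^{\pm F(\nu,\cdot)}$ are supported in $\{z\mid\nu\cdot z\ge0\}$.*

$3^\circ$ *$|2\operatorname{Re}F-\log m|\le CR^{-\gamma}$ everywhere, and $2\operatorname{Re}F=\log m$ for $\frac12\le|\xi|\le2$.*

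$4^\circ$ *$|\nabla_\nu F|\le C$ for $|\xi|=1$.*

$5^\circ$ *$\|\beta F(\nu,\cdot)\|_{\mathcal W}\le C_\beta$ for each $\beta\in C_0^\infty(\mathbb R^n)$.*

*Proof.* We construct $F(e_n,\xi)$, radial in $\xi'=(\xi_1,\dots,\xi_{n-1})$, and put $F(Oe_n,O\xi)=F(e_n,\xi)$ for orthogonal $O$. Derivatives in $\nu$ then correspond to rotation vector fields in $\xi$, so it suffices to estimate $\xi$-derivatives.

*Step 1: the factor carrying the order.* Let $\psi$ be the Fourier transform of a function in $C_0^\infty(\mathbb R_+)$ with integral 1. Following Grubb's construction [G90], set

$$\varkappa(\xi)=\langle\xi'\rangle\psi(s)+i\xi_n,\qquad s=\frac{\xi_n}{R^n\langle\xi'\rangle}.$$

We have $\partial^\alpha(\langle\xi'\rangle\psi(s))=O(\langle\xi'\rangle^{1-|\alpha|}\langle s\rangle^{-N})$ for all $N$, and $\langle\xi\rangle\le R^n\langle\xi'\rangle\langle s\rangle$. Thus $\varkappa$ is tame of order 1. Furthermore,

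$$\frac{\varkappa}{\langle\xi'\rangle+i\xi_n}=1+R^{-n}\,\frac{\xi_n}{\langle\xi'\rangle+i\xi_n}\,\frac{\psi(s)-1}s.\tag{4.2}$$

The two fractions on the right are holomorphic and bounded for $\operatorname{Im}\xi_n<0$. For real $\xi$, all their derivatives are bounded uniformly in $R$. Hence the principal logarithm $g$ of (4.2) is holomorphic and bounded in that half-plane, and $\partial^\alpha g=O(R^{-n})$ on $\mathbb R^n$ for all $\alpha$. Put $\log\varkappa=\log(\langle\xi'\rangle+i\xi_n)+g$.

*Step 2: the correction.* Define the real function

$$k(\xi)=\chi(\xi/R)\big[(1-\chi(R\xi))\ell(\xi)-(2a-2)\operatorname{Re}g(\xi)\big].$$

It is smooth, uniformly bounded and supported in $|\xi|\le2R$. By (4.1),

$$(2a-2)\log|\varkappa|+k-\log m=O(R^{-\gamma}),\quad\text{and it vanishes for }2/R\le|\xi|\le R.\tag{4.3}$$

Also $\|k\|_{\mathcal W}\le C$, because $\ell\in\mathcal W$ and $\chi(\cdot/R)\operatorname{Re}g$ has $H^n$-norm $O(R^{-n/2})$.

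By Lemma A.1 there is a real even $\theta\in\mathcal S(\mathbb R)$ such that $1-\theta$ vanishes to infinite order at 0 and $\hat\theta=0$ on $[-1,1]$. Then $\vartheta=1_{\mathbb R_+}(1-\theta)$ is smooth with bounded derivatives. Set

$$G=\mathcal F\big[\vartheta(R^2z_n)(\mathcal F^{-1}k)(z)\big],\qquad F(e_n,\cdot)=(a-1)\log\varkappa+G.$$

The Schwartz seminorms of $G$ grow at most polynomially in $R$, which gives $1^\circ$. We have $\|G\|_{\mathcal W}\le C$, and $\log\varkappa$ is uniformly smooth on bounded sets, which gives $5^\circ$. The function $G$ extends boundedly and holomorphically to $\operatorname{Im}\xi_n<0$. So $e^{\pm F}$ extend there with polynomial growth, and $2^\circ$ follows from the Paley–Wiener theorem.

Since $k$ is real and $\vartheta(t)+\vartheta(-t)=1-\theta(t)$,

$$2\operatorname{Re}G(\xi)=k(\xi)-\frac1{2\pi R^2}\int k(\xi',t)\,\hat\theta\Big(\frac{\xi_n-t}{R^2}\Big)dt.$$

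The last term is $O(R^{-1})$ and vanishes for $|\xi_n|\le R^2-2R$. With (4.3), this proves $3^\circ$.

*Step 3: the derivative on the sphere.* For $4^\circ$ we must bound $\nabla G$ on $|\xi|=1$. By (4.1) and Step 1,

$$|\nabla k(\xi',t)|\le C\min\{|t|^{\gamma-1},|t|^{-1}\},\tag{4.4}$$

and $k$ is uniformly smooth on $\frac12\le|\xi|\le\frac32$. Now $\nabla G=\mathcal F[\vartheta(R^2z_n)\mathcal F^{-1}\nabla k]$. The part of $\vartheta$ containing $\theta$ contributes at most $CR^{-2}\int_{|t|\le2R}|\nabla k(\xi',t)|\,dt\le C$. The part $1_{\mathbb R_+}$ contributes

$$\tfrac12\nabla k(\xi)+\frac1{2\pi i}\operatorname{p.v.}\!\int\frac{\nabla k(\xi',t)}{\xi_n-t}\,dt.$$

For $|\xi|=1$, the integral over $|t-\xi_n|\le\frac12$ is bounded by the uniform smoothness of $k$. The rest is bounded by (4.4). ∎

### 4.2 The operator

Write $\Omega=\{\rho>0\}$, with $\rho$ smooth and $\nabla\rho\ne0$ on $\partial\Omega$. Choose $d_0>0$ so small that $\int_0^1\nabla\rho(y+t(x-y))\,dt\ne0$ when $d(x)\le3d_0$ and $|x-y|\le2d_0$. Let $\nu(x,y)$ be the unit vector in this direction. Then

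$$\nu(x,y)\cdot(x-y)\text{ has the same sign as }\rho(x)-\rho(y).\tag{4.5}$$

Take $\zeta\in C_0^\infty(\{d<2d_0\};[0,1])$, equal to 1 where $d\le d_0$. Put $m_R=m\,e^{-\chi(R\xi)\ell(\xi)}$. This symbol is tame of order $2a-2$, satisfies $m_R/m=1+O(R^{-\gamma})$, and equals $m$ for $|\xi|\ge2/R$. Define

$$\Phi(x,y,\xi)=\zeta(x)F(\nu(x,y),\xi)+\tfrac12(1-\zeta(x))\log m_R(\xi),$$

$$Tv(x)=(2\pi h)^{-n}\iint e^{i(x-y)\cdot\xi/h}\,\chi\Big(\frac{2(x-y)}{d_0}\Big)e^{-\Phi(x,y,\xi)}v(y)\,dy\,d\xi.\tag{4.6}$$

Then $T=\operatorname{Op}(\tau+h\tau_1)$, where $\tau=e^{-\Phi(x,x,\xi)}$ and $\tau_1$ are tame of order $1-a$. By Lemma 4.1,

$$|\tau|^2m_R=1+O(R^{-\gamma}),\qquad|\tau|^2m=1\text{ for }\tfrac12\le|\xi|\le2,\qquad|\nabla_x\tau|\le C\text{ for }|\xi|=1.\tag{4.7}$$

Fix a real $\beta\in C_0^\infty(\{\frac12<|\xi|<2\})$ equal to 1 near $|\xi|=1$. Division by $p_1$ gives

$$\|(1-\beta(hD))v\|_1\le C\|Qv\|_{-1}.\tag{4.8}$$

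**Proposition 4.2.** *The following holds for small $h$.*

$1^\circ$ *$T\colon H_h^1\to H^a_h$ is invertible, $T$ and $T^{-1}$ are uniformly bounded, and $T\dot H^1(\overline\Omega)=\dot H^a(\overline\Omega)$.*

$2^\circ$ *On $\mathbb R^n$,*

$$T^*Q_aT=Q+hB+QEQ+Z.\tag{4.9}$$

*Here $B=\operatorname{Op}(r_0)$, where $r_0$ is real, tame of order 0 and uniformly bounded. For some $\delta_1>0$,*

$$\|E\|_{H_h^{-1}\to H^1_h}\le Ch^{\delta_1},\qquad\|Z\|_{H^1_h\to H_h^{-1}}\le Ch^{3/2}.$$

$3^\circ$ *There are operators $T_\pm$, uniformly bounded in $L_q(\mathbb R^n)$ for $2\le q\le\infty$, such that*

$$\|Tv-T_+v\|+\|v-T_-Tv\|\le C\big(\|Qv\|_{-1}+h^{1/2}\|v\|_1\big).\tag{4.10}$$

*Proof.* $1^\circ$. Define $T'$ by (4.6) with $e^{\Phi}$ in place of $e^{-\Phi}$. By (4.7) and Section 2.3, $T\colon H_h^1\to H_h^a$ and $T'\colon H_h^a\to H_h^1$ are uniformly bounded. Both $TT'-I$ and $T'T-I$ have norm $O(h^{3/4})$.

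Let $y\in\Omega$ and $x\notin\overline\Omega$. If $|x-y|\ge d_0$, both kernels vanish at $(x,y)$ because of the cutoff. Otherwise $\zeta(x)=1$, and the kernels are multiples of $(\mathcal F^{-1}e^{\mp F(\nu(x,y),\cdot)})((x-y)/h)$. These vanish by (4.5) and Lemma 4.1 $2^\circ$. Since $C_0^\infty(\Omega)$ is dense in the supported spaces, $T$ and $T'$ preserve support in $\overline\Omega$. So does $T^{-1}=T'(TT')^{-1}$, by the Neumann series.

$2^\circ$. Put $p=m_Rp_1$, which is tame of order $2a$. By rule (ii), $T^*p(hD)T$ has symbol $|\tau|^2p+hr$, with $r$ tame of order 2. The operator is symmetric, so $r$ is real. On $|\xi|=1$, all terms with an undifferentiated factor $p$ vanish, and

$$r=\operatorname{Im}(\bar\tau\{p,\tau\})+O(hR^K)=2a\operatorname{Im}(\bar\tau\,\xi\cdot\nabla_x\tau)+O(hR^K).$$

By (4.7), $r$ is therefore uniformly bounded on $|\xi|=1$.

Choose $K_1\ge1$ with $|\nabla_\xi r|\le CR^{K_1}$ for $|\xi|\le2$, and put $r_0=\chi(R^{K_1}p_1)\,r$. This symbol is real and tame of order 0. It is uniformly bounded by the mean value theorem. We can now write

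$$|\tau|^2p+hr=p_1+hr_0+p_1^2e,\qquad e=\frac{|\tau|^2m_R-1}{p_1}+h\,\frac{r-r_0}{p_1^2}.$$

Both numerators vanish where $|p_1|\le R^{-K_1}$. So $e$ is tame of order $-2$, and (4.7) gives $|e|\le C(R^{-\gamma}+hR^K)\langle\xi\rangle^{-2}$. By rule (iii), $\operatorname{Op}(e)\colon H_h^{-1}\to H^1_h$ has norm $O(R^{-\gamma}+h^{1/4})$. In the composition $Q\operatorname{Op}(e)Q$ the first-order terms cancel. Therefore

$$T^*p(hD)T=Q+hB+Q\operatorname{Op}(e)Q+O(h^2R^K)_{H_h^1\to H_h^{-1}}.$$

It remains to treat $T^*e_0(hD)T$, where $e_0=p_a-p=(m-m_R)p_1$. This multiplier is $O(R^{-\gamma})$ and is supported in $|\xi|\le\frac1{16}$. By rule (ii), $\chi(16hD)T(1-\chi(4hD))$ is $O(h^2R^K)$ from $H_h^1$ to $L_2$. Write $\chi(4\xi)=\chi_1(\xi)p_1(\xi)$ with $\chi_1\in C_0^\infty$. Then

$$T^*e_0(hD)T=QE_0Q+O(h^2R^K),\qquad E_0=\chi_1(hD)T^*e_0(hD)T\chi_1(hD),$$

and $E_0\colon H_h^{-1}\to H^1_h$ has norm $O(R^{-\gamma})$. This proves (4.9), with $E=\operatorname{Op}(e)+E_0$ and $\delta_1=\min\{\varepsilon\gamma,\frac14\}$.

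$3^\circ$. Let $T_\pm$ be the left quantizations of $\beta\tau^{\pm1}$. They are uniformly bounded in $L_2$ by rules (i) and (iii). Their norms in $L_\infty$ are at most $\sup_x\|\beta\tau^{\pm1}(x,\cdot)\|_{\mathcal W}$.

Take $\tilde\beta\in C_0^\infty(\{\frac12<|\xi|<2\})$ equal to 1 on $\operatorname{supp}\beta$. Then $\beta\tau^{\pm1}=\beta\exp(\mp\tilde\beta\,\Phi(x,x,\cdot))$. This is uniformly bounded in the Banach algebra $\mathcal W$ by Lemma 4.1 $5^\circ$. Interpolation gives the $L_q$-bounds.

Finally, $T_+-T\beta(hD)$ and $T_-T-\beta(hD)$ are $O(h^{3/4})$ from $H^1_h$ to $L_2$. Together with (4.8), this gives (4.10). ∎

*Proof of Theorem 1.1.* The operator $B$ is uniformly bounded by rule (iii). By (4.9), the left-hand side of (1.2) is at most

$$Ch^{\delta_1}\|Qv\|_{-1}\|Qw\|_{-1}+Ch^{3/2}\|v\|_1\|w\|_1.$$

By (3.1), (2.2) and (2.1), this is at most $C(h^{\delta_1}|\log h|+h^{1/2})N_1(v)N_1(w)$. Take $\delta=\delta_1/2$. ∎

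## 5. Transfer of eigenvalues and quasimodes

We first show that the comparison works in both directions. In this section and the next, $(b,c,U)$ denotes either $(1,a,T)$ or $(a,1,T^{-1})$. Thus $U$ maps $\dot H^b(\overline\Omega)$ onto $\dot H^c(\overline\Omega)$.

**Proposition 5.1.** *For small $h$ and $v,w\in\dot H^b(\overline\Omega)$,*

$$|(A_cUv,Uw)-(A_bv,w)|\le Ch\|v\|_b\|w\|_b+Ch^{\delta/2}N_b(v)N_b(w).\tag{5.1}$$

*Proof.* For $U=T$ this follows from (1.2). For $U=T^{-1}$ it follows from (1.2), applied to $T^{-1}v$ and $T^{-1}w$, once we know that

$$N_1(T^{-1}v)\le C\widetilde N_a(v)\le C|\log h|^{1/2}N_a(v).\tag{5.2}$$

Let $v_j$ be a spectral piece of $v$ with respect to $A_a$, and put $z=T^{-1}v_j$. If $j\le J$, apply (1.2) to $z$ and $z'=(\operatorname{sgn}A_1)z$:

$$N_1(z)^2=(A_1z,z')+h\|z\|^2\le C2^jh\|v_j\|_a^2+Ch^\delta N_1(z)^2.$$

For small $h$, this gives $N_1(z)\le CN_a(v_j)$. If $j=J+1$, then $N_1(z)\le C\|z\|_1\le C\|v_j\|_a\le CN_a(v_j)$. Summation proves (5.2). ∎

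**Corollary 5.2.** $\sup_j|\lambda_j(a)-\lambda_j(1)|<\infty$.

*Proof.* Take $h^{-1}=\lambda_j(b)+L$ with $L$ large. On the span of the first $j$ eigenfunctions of $P_b$, we have $-1\le A_b\le-\min\{2b,1\}Lh$. For $v\ne0$ in this span, (5.1) gives

$$(A_cUv,Uv)\le-\tfrac12\||A_b|^{1/2}v\|^2+Ch\|v\|^2<0,$$

when $L$ is large, independently of $j$. By the min-max principle, $\lambda_j(c)<\lambda_j(b)+L$. ∎

Combined with Seeley's theorem for $a=1$ [Se80], this gives Weyl's law for $P_a$ with remainder $O(\lambda^{n-1})$. For that conclusion, see also [I16].

**Proposition 5.3.** *Let $u\in D(P_c)$ satisfy $\|u\|=1$ and $\|A_cu\|\le C_0h$. Then $v=U^{-1}u$ satisfies*

$$\|v\|_b\le C,\qquad N_b(v)\le\widetilde N_b(v)\le Ch^{1/2}.\tag{5.3}$$

*Proof.* By (2.1), $\|u\|_c\le C$, and hence $\|v\|_b\le C$. By (5.1),

$$|(A_bv,w)|\le Ch\|w\|_b+Ch^{\delta/2}N_b(v)N_b(w).$$

The choice $w=(\operatorname{sgn}A_b)v$ gives $N_b(v)\le Ch^{1/2}$. The choice $w=(\operatorname{sgn}A_b)v_j$ then gives

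$$N_b(v_j)^2\le Ch\|v_j\|_b+Ch^{(1+\delta)/2}N_b(v_j).$$

By (2.2), $N_b(v_j)\le Ch^{1/2}(2^{-j/2}+h^{\delta/2})$. There are $O(|\log h|)$ values of $j$, so the sum is $O(h^{1/2})$. ∎

## 6. Eigenfunction and gradient estimates

### 6.1 Estimates in $L_q$

Put $s_q=n(\frac12-\frac1q)$.

**Lemma 6.1.** *For large $\lambda$, $\Gamma_{b,q}(\lambda)\ge C^{-1}\lambda^{s_q-1/2}$.*

*Proof.* Take $x_0\in\Omega$ and $\phi\in C_0^\infty(\mathbb R^n)$ with $\|\phi\|=1$. Let $u=(\eta\lambda)^{n/2}\phi(\eta\lambda(x-x_0))$. For a small fixed $\eta$ and large $\lambda$, $u$ is supported in $\Omega$ and $(P_bu,u)\le\frac12\lambda^{2b}$. By duality, with $j$ running through integers,

$$\tfrac12\le\sum_{0\le j\le\lambda}\|\Pi^b_ju\|^2\le(\lambda+1)\Gamma_{b,q}(\lambda)^2\|u\|_{L_{q'}}^2\le C\lambda^{1-2s_q}\Gamma_{b,q}(\lambda)^2.\qquad∎$$

*Proof of Theorem 1.2.* Let $\lambda=1/h$ be large. Put $M=\|\Pi^c_\lambda\|_{L_2\to L_q}$ and $\Gamma=\Gamma_{b,q}(2\lambda)$. Both are finite by Section 2.2. It suffices to prove $M\le C\Gamma$, since $\Gamma_{b,q}$ is nondecreasing and eventually positive, and bounded frequencies contribute a constant.

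Let $u=\Pi^c_\lambda u$ with $\|u\|=1$. Then Proposition 5.3 applies to $v=U^{-1}u$. For $j\le J$, the frequencies of $v_j$ lie in at most $C2^j$ disjoint intervals $[\mu,\mu+1)$ with $\mu\le2\lambda$. By the Cauchy–Schwarz inequality,

$$\|v_j\|_{L_q}\le C2^{j/2}\Gamma\|v_j\|\le C\Gamma h^{-1/2}N_b(v_j).$$

Hence (5.3) gives

$$\|v-v_{J+1}\|_{L_q}\le C\Gamma,\qquad\|v_{J+1}\|\le Ch^{1/2}.\tag{6.1}$$

We now return from $v$ to $u$. If $U=T$, then $\|Qv\|_{-1}\le Ch^{1/2}$ by (3.1) and (5.3), so (4.10) gives $\|u-T_+v\|\le Ch^{1/2}$. If $U=T^{-1}$, then $v=Tu$ and $\|Qu\|_{-1}\le Ch^{1/2}$ by Lemma 3.3, so (4.10) gives $\|u-T_-v\|\le Ch^{1/2}$. In both cases (6.1) implies

$$u=u'+u'',\qquad\|u'\|_{L_q(\mathbb R^n)}\le C\Gamma,\qquad\|u''\|_{L_2(\mathbb R^n)}\le Ch^{1/2}.$$

For $0<\eta<1$, Bernstein's inequality and Lemma 6.1 yield

$$\|\chi(\eta hD)u\|_{L_q}\le C\Gamma+C_\eta h^{1/2-s_q}\le C_\eta\Gamma.\tag{6.2}$$

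The remaining part of $u$ is controlled by the transmission space estimate. Since $P_cu$ belongs to the same cluster, $\|P_cu\|_{L_q}\le C\lambda^{2c}M$. Lemma 2.1, with $c$ in place of $a$, gives

$$\|u\|_{X^c}\le C\lambda^cM.\tag{6.3}$$

Thus $\|(1-\chi(\eta hD))u\|_{L_q}\le C(\eta h)^c\|u\|_{X^c}\le C\eta^cM$. Adding (6.2) and taking the supremum over $u$, we find $M\le C_\eta\Gamma+C\eta^cM$. A small fixed $\eta$ completes the proof. ∎

*Proof of Corollary 1.3.* The estimates follow from Theorem 3.1 and the first inequality in (1.3). The optimality in $1^\circ$ is Lemma 6.1. The optimality in $2^\circ$ follows from Theorem 3.1 and the second inequality in (1.3). ∎

### 6.2 Pointwise estimates of $u$ and its derivatives

*Proof of Theorem 1.4.* Let $\|u\|=1$, $h=1/\lambda$ and $M_0=\lambda^{(n-1)/2}$. By (1.4) and (6.3) with $q=\infty$,

$$\|u\|_{L_\infty}\le CM_0,\qquad\|u\|_{C_*^a(\mathbb R^n)}\le C\lambda^aM_0.$$

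Fix an integer $N>a$. For $x\in\Omega$, let $x+y$ be a nearest boundary point. If $d(x)$ is below a fixed constant, the points $x+y,\dots,x+Ny$ lie outside $\Omega$. Then $|u(x)|$ equals the modulus of the $N$-th difference of $u$ with step $y$, which is at most $C|y|^a\|u\|_{C^a_*}$. Therefore

$$|u(x)|\le CM_0\min\{1,\lambda d(x)\}^a,\qquad x\in\Omega.\tag{6.4}$$

The same bound holds for each $u^{(l)}=(h^{2a}P_a)^lu$, with a constant depending on $l$, because $u^{(l)}$ lies in the same cluster.

Fix $x_0\in\Omega$, put $\varrho=\min\{d(x_0),h\}$, and rescale:

$$V_l(y)=M_0^{-1}(h/\varrho)^a\,u^{(l)}(x_0+\varrho y).$$

By (6.4), $|V_l(y)|\le C_l\langle y\rangle^a$ on $\mathbb R^n$. For $|y|<1$ we have $(-\Delta)^aV_l=(\varrho/h)^{2a}V_{l+1}$, where $\varrho/h\le1$.

For $0<t<t'<1$ and $s\ge0$ there is the interior estimate

$$\|V\|_{C_*^{s+2a}(|y|<t)}\le C\big(\|(-\Delta)^aV\|_{C_*^s(|y|<t')}+\sup\langle y\rangle^{-a}|V|\big).$$

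For $\chi V$ this is elliptic regularity. The part $(1-\chi)V$ contributes a smooth term, since the kernel of $(-\Delta)^a$ away from 0 is a multiple of $|y|^{-n-2a}$.

Applying the estimate successively to $V_l,V_{l-1},\dots,V_0$ on shrinking balls, with $l$ large, we obtain $|\partial^\alpha V_0(0)|\le C_\alpha$. This is (1.6). ∎

## 7. Propagation and control

*Proof of Theorem 1.5 $1^\circ$.* We pass to subsequences freely and omit the index $k$. The hypothesis says that $\|A_au\|=o(h)$. Put $v=T^{-1}u$. By (5.3) and (3.1),

$$\|v\|_1\le C,\qquad N_1(v)+\|Qv\|_{-1}\le Ch^{1/2}.\tag{7.1}$$

Let $\mu$ and $\tilde\mu$ be the measures of $u$ and $v$. By (7.1), $\tilde\mu$ is carried by $\overline\Omega\times\mathbb S^{n-1}$. For $\sigma\in C_0^\infty(\mathbb R^{2n})$ or $\sigma=1$, the calculus together with (4.7) and (4.8) gives

$$(\operatorname{Op}(\sigma)u,u)=(T^*\operatorname{Op}(\sigma)T\beta(hD)v,v)+o(1)=(\operatorname{Op}(\sigma\beta/m)v,v)+o(1).$$

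Since $m=a$ on the sphere, $\mu=\tilde\mu/a$, and $\mu$ has mass 1.

To apply Theorem 3.2, we correct $v$ by a small term. By (1.2), (7.1) and (2.1), the following holds in the dual of $\dot H^1(\overline\Omega)$:

$$A_1v=-h\,r^+Bv+f_0,\qquad|(f_0,w)|\le o(h^{1/2})N_1(w).$$

Put $z=(A_1+ih)^{-1}f_0$. The spectral theorem gives $N_1(z)=o(h^{1/2})$, so $\|z\|_1=o(1)$. Thus $v-z$ also has the measure $\tilde\mu$, and

$$A_1(v-z)=hf,\qquad f=-r^+Bv+iz.$$

Here $f$ is bounded in $L_2(\Omega)$. In particular, $v-z\in H^2(\Omega)\cap H^1_0(\Omega)$.

For real $\sigma\in C_0^\infty(\mathbb R^{2n})$, Lemma A.2 gives

$$(\operatorname{Op}(\sigma)e^+f,v-z)=-(Bv,1_\Omega\operatorname{Op}(\sigma)v)+o(1)=-(Bv,\operatorname{Op}(\sigma)v)+o(1).$$

The operators $B$ and $\operatorname{Op}(\sigma)$ are selfadjoint, and their commutator is $O(h^{3/4})$. So the imaginary part tends to 0. By Theorem 3.2, $\tilde\mu$ is invariant, and hence so is $\mu$. ∎

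*Proof of Theorem 1.5 $2^\circ$.* If (1.7) fails, there is a sequence as in $1^\circ$ with $\|u_k\|_{L_2(\omega)}\to0$. Its measure vanishes on the open part of $\Sigma$ over $\omega$. The translates of this set under the flow cover the compact space $\Sigma$. By invariance the measure is zero, which is a contradiction.

The passage to (1.8) follows Burq and Zworski [BZ04]. Let $L$ be large. On the spectral subspace $P_a\ge2L$ we have, for all $s\in\mathbb R$,

$$\|u\|\le\epsilon_L\|(P_a-s)u\|+C\|u\|_{L_2(\omega)},\qquad\epsilon_L=CL^{(1-2a)/(2a)}+L^{-1}.$$

This follows from (1.7) for $s\ge L$, and from the spectral theorem for $s<L$.

Let $u_0\in D(P_a)$ lie in this subspace, and let $0\ne\phi\in C_0^\infty((0,\frac12))$. Apply the inequality to the Fourier transform in $t$ of $\phi(t/t_0)e^{itP_a}u_0$. Plancherel's theorem gives

$$\big(t_0^{1/2}\|\phi\|-\epsilon_Lt_0^{-1/2}\|\phi'\|\big)\|u_0\|\le C\|e^{itP_a}u_0\|_{L_2((0,t_0/2)\times\omega)}.$$

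If $a>\frac12$, the factor on the left is positive for any given $t_0$ when $L$ is large. If $a=\frac12$, it is positive for large $t_0$. Thus (1.8) holds on $(0,t_0/2)$ for all $u_0$, up to a term of finite rank.

That term is removed by the compactness-uniqueness argument of [BLR92]. For $t\in[t_0/2,t_0]$, the data whose solutions vanish on $(0,t)\times\omega$ form a decreasing family of finite-dimensional spaces. The family is constant on some interval, and the corresponding space is then invariant under $e^{itP_a}$.

If this space were nonzero, it would contain an eigenfunction $u$ with $u=(-\Delta)^au=0$ on $\omega\cap\Omega$. For $0<a<1$, a function in $L_2(\mathbb R^n)$ with this property on a nonempty open set is zero [GSU20, Th. 1.2]. So the observation map on $(0,t_0)$ is injective, and the finite rank term can be dropped by compactness. ∎

## Appendix A. Two auxiliary lemmas

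**Lemma A.1.** *There is a real even $\theta\in\mathcal S(\mathbb R)$ with $\theta(0)=1$, $\theta^{(j)}(0)=0$ for all $j\ge1$, and $\hat\theta=0$ on $[-1,1]$.*

*Proof.* By [S70, Ch. VI, §3.2] there is a real, continuous, rapidly decreasing function $f$ on $[1,\infty)$ with $\int f=1$ and $\int t^jf\,dt=0$ for $j\ge1$. Take a real $\phi\in C_0^\infty((1,2))$ with integral 1, and set

$$f_1(t)=\int_1^\infty\phi(t/s)f(s)\,\frac{ds}s.$$

Then $f_1$ is a Schwartz function supported in $[1,\infty)$, with the same moments as $f$. Define $\theta$ by $\hat\theta(t)=\pi(f_1(t)+f_1(-t))$. ∎

**Lemma A.2.** *Let $v=v_h\in\dot H^1(\overline\Omega)$ satisfy $\|v\|_1\le C$ and $\|Qv\|_{-1}\to0$ as $h\to0$. Then $\|\operatorname{Op}(\sigma)v\|_{L_2(\mathbb R^n\setminus\Omega)}\to0$ for every $\sigma\in C_0^\infty(\mathbb R^{2n})$.*

*Proof.* By (4.8) we may replace $\sigma$ by $\sigma\beta$. On $\mathbb R^n\times\operatorname{supp}\beta$, approximate $\sigma$ uniformly by finite sums of terms $\phi(x)\xi^\alpha$ with $\phi\in C_0^\infty$. By Section 2.3, it then suffices to treat $w=(hD)^\alpha\beta(hD)v$.

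The function $w$ is bounded in every $H^s_h$. Outside $\overline\Omega$ it agrees with $w'=-(hD)^\alpha(1-\beta(hD))v$, and $\|w'\|_{-|\alpha|}\to0$ by (4.8).

Given $\eta>0$, choose a real cutoff $\phi_h$ that vanishes near $\overline\Omega$, equals 1 at distance $\ge\eta h$ from $\Omega$, and has derivatives of order $j$ of size $O((\eta h)^{-j})$. Then $\|\phi_hw\|^2=(w',\phi_h^2w)\to0$. By the trace inequality on parallel hypersurfaces, the remaining exterior layer of width $\eta h$ contributes at most $C\eta\|w\|_1^2$ to the squared norm. Let $\eta\to0$. ∎
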